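\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\KL}{\operatorname{KL}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{problem}{Problem}

\begin{document}
\title{On Sierksma's bound for the number of Tverberg partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sierksma conjectured that $N+1$ points in $\R^d$, where $N=(d+1)(q-1)$, have at least $((q-1)!)^d$ Tverberg partitions into $q$ blocks. The known lower bounds reach about the square root of this number. We prove the conjectured bound up to a factor $3^N$ for all $d$ and $q$, up to $(2+o(1))^N$ for $q\to\infty$, and up to $(1+o(1))^N$ in the plane. The proofs use mixed volumes, random bases, and a count of Birch partitions. They need no equivariant topology.
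\end{abstract}

\section{Introduction}
We begin with Tverberg's theorem \cite{Tv} of 1966, whose planar case goes back to Birch \cite{Bi}. Throughout, $d\ge1$, $q\ge2$ and $N=(d+1)(q-1)$.

\begin{theorem}
Every set of $N+1$ points in $\R^d$ has a partition into $q$ blocks whose convex hulls intersect.
\end{theorem}

\begin{definition*}
Such a partition is a \emph{Tverberg partition}, and $T(X)$ is the number of unordered Tverberg partitions of $X$. A \emph{Birch partition} for a point $p$ is a partition into blocks of size $d+1$ whose convex hulls contain $p$.
\end{definition*}

Place $q-1$ points near each vertex of a simplex, and one point at its center. This set has $((q-1)!)^d$ Tverberg partitions, and Sierksma conjectured in 1979 that no set has fewer. Beyond the easy cases $d=1$ and $q=2$, this is known only for $d=2$, $q=3$; see Hell \cite{H3} and Sober\'on \cite{So}.

Hell \cite{H2} showed that, in general position, one Birch partition into $k$ blocks forces $k!$ of them. He deduced $T(X)\ge(q-d)!$. Bounds that grow with $d$ were found by Vu\v{c}i\'c and \v{Z}ivaljevi\'c \cite{VZ} for primes $q$, and by Hell \cite{H1} for prime powers. Recently M.~and P.~Blagojevi\'c \cite{BB} extended them to all $q$.

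\begin{theorem}[\cite{BB}]\label{thm-known}
Let $q=\ell p^r+s\ge3$ with $p$ prime, $\ell,r\ge1$ and $s\ge0$. Then
\[T(X)\ge\frac{p^r}{q!}\Big(\frac{p^r}{r+1}\Big)^{\lceil (q-1-2s)(d+1)/2\rceil}.\]
\end{theorem}

For large $q$ these bounds, and the refinements in \cite{BB}, give at best about the square root of Sierksma's number. Our first result closes the gap up to a constant factor per point.

\begin{theorem}\label{thm-main}
Let $X$ be a set of $N+1$ points in $\R^d$. Then:
\begin{enumerate}[\rm i)]
\item $T(X)\ge 3^{-N}((q-1)!)^d$. More precisely,
\[T(X)\ge\frac{\beta_q^{\,d+1}}{(q-1)!},\qquad\text{where }\ \beta_q=\sqrt{2q}\,\Big(\frac{q(q-1)}{8e^2}\Big)^{(q-1)/2}.\]
\item $T(X)\ge 2^{-N}e^{-CN\log q/\sqrt q}\,((q-1)!)^d$ for an absolute constant $C$.
\end{enumerate}
\end{theorem}

Thus the minimum of $T(X)$ is $((q-1)!)^{d(1-o(1))}$ as $q\to\infty$, uniformly in $d$. For $q\ge27$ the base $\beta_q$ exceeds $(q/2)^{(q-1)/2}$, which bounds the growth rate in $d$ of Theorem~\ref{thm-known}. For small $q$ the earlier bounds remain better.

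Our second result gives the optimal exponential rate in the plane.

\begin{theorem}\label{thm-plane}
For every $\varepsilon>0$ and all sufficiently large $q$, every set $X$ of $3q-2$ points in $\R^2$ satisfies $T(X)\ge(1-\varepsilon)^q((q-1)!)^2$.
\end{theorem}

We do not prove Sierksma's conjecture itself. We show in Section~\ref{sec-further} that even the analogue of Theorem~\ref{thm-plane} for some $d\ge3$ would determine the constant in the first selection lemma in that dimension.

Sections~\ref{sec-all} and~\ref{sec-large} prove the two parts of Theorem~\ref{thm-main}, and Section~\ref{sec-plane} proves Theorem~\ref{thm-plane}. Being a Tverberg partition is a closed condition, so we may perturb $X$ and assume that it is generic. We write $k=q-1$ and $D=d+1$, so that $N=kD$.

\section{On the number of Tverberg partitions}\label{sec-all}
We use Sarkaria's tensor construction \cite{Sa,BO} and weight each partition by a determinant. Let $a=(a_1,\dots,a_N)$ be a family spanning $\R^D$. Let $v_1,\dots,v_q$ span $\R^k$ and have sum zero. Any $k$ of the $v_j$ have the same absolute determinant $\delta$. Put $u_{ij}=a_i\otimes v_j\in\R^N$.

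A set $S\subset[N]\times[q]$ is a \emph{basis} if the vectors $u_{ij}$, $(i,j)\in S$, form a basis of $\R^N$. We write $A_S$ for their matrix and $\cone(S)$ for their closed cone. The \emph{type} $m(S)=(m_1,\dots,m_N)$ counts the elements of $S$ in each row $\{i\}\times[q]$; note that $m_i\le k$. The \emph{weight} $w(S)=|\det A_S|/\delta^D$ does not depend on the choice of the $v_j$. Call $\eta\in\R^N$ \emph{generic} if it is not in the span of fewer than $N$ of the $u_{ij}$, and for such $\eta$ put
\[c_m=\sum_{S:\ m(S)=m,\ \eta\in\cone(S)}w(S),\qquad M(a)=c_{(1,\dots,1)}.\]

For color classes of three vectors with sum zero, Hajiaghayi \cite{Ha} showed that such a sum is independent of $\eta$ and is a mixed volume. He used this to compute a Tverberg partition; see also the colorful Gale transforms of \cite{AB}. We need the following version.

\begin{lemma}\label{lem-volume}
The numbers $c_m$ do not depend on $\eta$. There are polytopes $K_1,\dots,K_N$ such that the volume of $x_1K_1+\dots+x_NK_N$ is a positive constant times
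\[\sum_m c_m\prod_{i=1}^N\frac{x_i^{k-m_i}}{(k-m_i)!}.\]
\end{lemma}
\begin{proof}
Let $\Delta=\{y\in\R^k:\langle y,v_j\rangle\le1\text{ for all }j\}$ and $P=x_1\Delta\times\dots\times x_N\Delta$ with all $x_i>0$. The slacks $s_{ij}=x_i-\langle y_i,v_j\rangle$ of a point $(y_1,\dots,y_N)$ satisfy $\sum_js_{ij}=qx_i$. Define an injection $\iota:\R^N\to(\R^k)^N$ by $\langle(\iota z)_i,v\rangle=\langle z,a_i\otimes v\rangle$. Adding $\iota z$ to a point lowers $s_{ij}$ by $\langle z,u_{ij}\rangle$. Let $\pr$ be the orthogonal projection along the image of $\iota$. Then $\pr P=\sum x_iK_i$, where $K_i$ is the projection of the $i$-th copy of $\Delta$.

For a basis $S$ let $F_S$ be the face of $P$ on which the slacks in $S$ vanish. On a fiber $\{z:y+\iota z\in P\}$ maximize $\langle z,\eta\rangle$. By linear programming duality, a point is optimal if and only if it lies on some $F_S$ with $\eta\in\cone(S)$. As $\eta$ is generic, the optimum is unique. Hence the projections of these faces cover $\pr P$. Two of them meet only in $\pr(F_S\cap F_{S'})$, which has measure zero.

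Choose $k$ slacks in each row, including those in $S$. They are coordinates on $(\R^k)^N$ with Jacobian $\delta^N$. In these coordinates $F_S$ is a product of simplices of volumes $(qx_i)^{k-m_i}/(k-m_i)!$. So the prism $F_S+\iota([0,1]^N)$ has volume
\[\delta^{-N}|\det A_S|\prod_i\frac{(qx_i)^{k-m_i}}{(k-m_i)!}.\]
This is the volume of $\pr F_S$ times a constant independent of $S$. Since $\sum m_i=N$, summing over $S$ gives the formula. The volume does not depend on $\eta$, so neither do its coefficients.
\end{proof}

A family of $jD$ vectors in $\R^D$ is \emph{isotropic} if they are unit vectors with $\sum a_ia_i^T=jI$. Suppose that any $D$ vectors of a family are independent. By Forster's theorem \cite{Fo}, an invertible linear map followed by normalizing the lengths makes it isotropic.

Let $X=\{p_0,\dots,p_N\}$. Apply this to the vectors $(p_i,1)$, $1\le i\le N$. From now on $a$ is the resulting isotropic family, and $a_0$ is the image of $(p_0,1)$ under the same linear map.

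\begin{lemma}\label{lem-count}
$T(X)\ge M(a)/k!$.
\end{lemma}
\begin{proof}
A basis $S$ of type $(1,\dots,1)$ is the graph of a map $\pi:[N]\to[q]$. We first show $w(S)\le1$. Let $G$ be the $qD\times qD$ matrix with columns $a_i\otimes e_{\pi(i)}$, $i\in[N]$, and $e_l\otimes(1,\dots,1)$, $l\in[D]$. The map $e_j\mapsto(v_j,1/q)$ has absolute determinant $\delta$ and sends $(1,\dots,1)$ to $(0,1)$. Hence $w(S)=|\det G|$.

The $a_i$ are unit vectors, so orthonormalizing each group $\{a_i:\pi(i)=j\}$ does not decrease $|\det G|$. Complete each group to an orthonormal basis of $\R^D$. This takes $qD-N=D$ new unit vectors in total, and $|\det G|$ is now their absolute determinant. It is at most $1$ by Hadamard's inequality.

So every generic $\eta$ lies in the cones of at least $M(a)$ maps $\pi$. The cones are closed, so the same holds for $\eta=-a_0\otimes v_q$. For such a map put $\pi(0)=q$. Then $\sum_{i=0}^Nt_ia_i\otimes v_{\pi(i)}=0$ with $t_i\ge0$ and $t_0=1$. Hence the $q$ sums $\sum_{\pi(i)=j}t_ia_i$ are equal. They are nonzero, because the $a_i$ lie in an open halfspace. So the fibers of $\pi$ form a Tverberg partition. Each partition arises from at most $k!$ maps.
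\end{proof}

It remains to bound $M(a)$ from below. The next lemma compares it with a sum over all types. This is Gurvits's capacity method \cite{Gu}, in a variant of the form given by Br\"and\'en, Leake and Pak \cite{BLP}.

A homogeneous polynomial $\sum f_\alpha x^\alpha$ is \emph{denormalized Lorentzian} if $\sum f_\alpha x^\alpha/\alpha!$ is Lorentzian in the sense of Br\"and\'en and Huh. We only use these facts from \cite{BH}:
\begin{itemize}
\item Volume polynomials of Minkowski sums of compact convex sets are Lorentzian.
\item Denormalized Lorentzian polynomials are closed under products, and under taking the coefficient of a power of one variable.
\item A bivariate form is denormalized Lorentzian if and only if its coefficients are nonnegative and log-concave without internal zeros.
\end{itemize}

\begin{lemma}\label{lem-capacity}
$\displaystyle M(a)\ge e^{-N}\inf_{\lambda>0}\ \sum_mc_m\prod_{i=1}^N\frac{\lambda_i^{m_i-1}}{m_i!}$.
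\end{lemma}
\begin{proof}
Let $G_i$ be the sum of $c_m\prod_{l>i}\lambda_l^{m_l-1}/m_l!$ over all $m$ with $m_1=\dots=m_i=1$. Then $G_N=M(a)$, so it suffices to show $\inf G_i\ge e^{-1}\inf G_{i-1}$.

Fix $\lambda_l>0$ for $l>i$ and write $G_{i-1}=\sum_tb_t\lambda_i^{t-1}/t!$, so that $G_i=b_1$. By Lemma~\ref{lem-volume}, the polynomial $\sum_mc_m\prod_lx_l^{k-m_l}$ is denormalized Lorentzian. Multiply it by
\[\prod_{l<i}x_l\cdot\prod_{l>i}\ \sum_{j=0}^k\frac{\lambda_l^{j-1}}{j!}x_l^jz^{k-j},\]
and take the coefficient of $\prod_{l\ne i}x_l^k$. The result is a form in $x_i$ and $z$ with coefficients $b_t$. Hence $(b_t)$ is log-concave without internal zeros.

If $b_1=0$, then $b_0=0$ or all $b_t$ with $t\ge1$ vanish, and $\inf_{\lambda_i}G_{i-1}=0$. Otherwise there is $\theta>0$ with $b_t\le b_1\theta^{t-1}$ for all $t$. Then $\lambda_i=1/\theta$ gives $G_{i-1}\le eb_1$.
\end{proof}

We estimate the sum in Lemma~\ref{lem-capacity} by means of a random basis.

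\begin{lemma}\label{lem-random}
Let $u_1,\dots,u_n\in\R^l$ be unit vectors with $\sum u_su_s^T=\rho I$, and put $g_{st}=\langle u_s,u_t\rangle$. Choose an $l$-subset $B$ with probability $\det(u_s:s\in B)^2/\rho^l$. Then $\Pr(s\in B)=1/\rho$, $\Pr(s,t\in B)=(1-g_{st}^2)/\rho^2$ for $s\neq t$, and
\[\E\sum_{s\ne t\in B}g_{st}\le\Big|\frac1\rho\sum_su_s\Big|^2.\]
\end{lemma}
\begin{proof}
This is the determinantal measure of the projection matrix $(g_{st}/\rho)$, so the two probabilities are principal minors of that matrix \cite{Ly}. The expectation equals
\[\rho^{-2}\sum_{s,t}(g_{st}-g_{st}^3)=\rho^{-2}\Big|\sum_su_s\Big|^2-\rho^{-2}\Big|\sum_su_s^{\otimes3}\Big|^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}\,i)]
Let the $v_j$ be the vertices of a regular simplex on the unit sphere. Then $\sum v_jv_j^T=(q/k)I$, and $q\delta^2=(q/k)^k$ by Cauchy--Binet. The $u_{ij}$ are unit vectors with $\sum u_{ij}=0$ and $\sum u_{ij}u_{ij}^T=qI$.

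Let $\gamma$ be the standard Gaussian measure on $\R^N$. Averaging over $\eta$ gives
\[c_m=\sum_{m(S)=m}w(S)\,\gamma(\cone S).\]
Let $\xi$ be a vector of independent absolute values of standard Gaussians; each has mean $\sqrt{2/\pi}$. Put $H(S)=\sum_{s\ne t\in S}g_{st}$. A change of variables and Jensen's inequality give
\[\gamma(\cone S)=2^{-N}|\det A_S|\ \E\exp\Big(-\frac12\sum_{s\ne t\in S}\xi_s\xi_tg_{st}\Big)\ge2^{-N}|\det A_S|\,e^{-H(S)/\pi}.\]

Now choose $S$ as in Lemma~\ref{lem-random}, with $\rho=q$. Then $\E H(S)\le0$ and $\E m_i=1$. Two vectors in the same row have inner product $-1/k$, so $\E\,m_i(m_i-1)=1-1/k$. Using $m_i!\le2^{m_i(m_i-1)/2}$ and Jensen's inequality again, we get for every $\lambda>0$
\[\sum_mc_m\prod_i\frac{\lambda_i^{m_i-1}}{m_i!}\ge\frac{(q/2)^N}{\delta^D}\,\E\Big[e^{-H(S)/\pi}\prod_i\frac{\lambda_i^{m_i-1}}{m_i!}\Big]\ge\frac{(q/2)^N}{\delta^D}\,2^{-(N-D)/2}.\]
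Lemma~\ref{lem-capacity} yields $M(a)\ge\beta_q^D$, and Lemma~\ref{lem-count} gives the precise bound.

Finally, $(q/k)^{k+1}\ge e$ and $k!\le e\sqrt k\,(k/e)^k$ give $\beta_q\ge\sqrt{2/e}\;8^{-k/2}k!$. This is at least $3^{-k}k!$ for $k\ge3$. For $k\le2$ the bound $3^{-N}(k!)^d$ is less than $1$.
\end{proof}

\section{On partitions with many blocks}\label{sec-large}
The factor $8^{-k/2}$ above contains a loss from bases that use a row twice. We avoid it by choosing the blocks one at a time. For a $D$-subset $B$ of $a$, we also write $B$ for its matrix. Put $M(\emptyset)=1$.

\begin{lemma}\label{lem-recursion}
Let $Y$ be a subfamily of $a$ with $jD$ elements, and let $\gamma$ be a probability measure on $\R^D$ with a density. Then
\[M(Y)\ge\sum_{B\subset Y,\ |B|=D}|\det B|\,\gamma(\cone B)\,M(Y\setminus B).\]
\end{lemma}
\begin{proof}
For $j=1$ we have $M(Y)=|\det Y|$. For $j\ge2$ use the vectors $e_1,\dots,e_j$ and $-\sum e_l$ as the $v$'s. Dropping the last coordinate kills $e_j$ and leaves the corresponding system for $j-1$.

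Take $\eta=\eta'+R\,p\otimes e_j$, where $p\in\R^D$, the vector $\eta'\in\R^D\otimes\R^{j-1}$ is generic for all $Y\setminus B$, and $R$ is large. Let $p$ be interior to $\cone B$, and let $S'$ be a basis counted in $M(Y\setminus B)$ for $\eta'$. Extend $S'$ by assigning $e_j$ to the elements of $B$. The resulting matrix is block triangular and has weight $|\det B|\,w(S')$. For large $R$ its cone contains $\eta$ in its interior. Distinct pairs $(B,S')$ give distinct bases. Perturb $\eta$ to a generic vector, apply Lemma~\ref{lem-volume}, and average over $p$.
\end{proof}

\begin{lemma}\label{lem-step}
Let $Y$ be an isotropic family of $jD$ vectors, $j\le k$, and choose $B\subset Y$ with probability $(\det B)^2/j^D$. There are a probability measure $\gamma$ with a density, and a function $f$ on $D$-subsets, such that for all $B$ and all $s>0$
\[\gamma(\cone B)\ge2^{-D}|\det B|\,e^{-f(B)},\qquad\log\E e^{sf(B)}\le2sD/q+C_0s^2D\log q.\]
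Here $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
Put $L=2\sqrt{\log q}$ and $W=\{w:|\langle w,y\rangle|\le L\text{ for all }y\in Y\}$, and let
\[\phi(x)=\max_{w\in W}\big(\langle w,x\rangle-|w|^2/2\big).\]
The function $\phi$ is even and convex, it is at most $|x|^2/2$, and it is $L$-Lipschitz in the direction of each $y\in Y$.

By \v{S}id\'ak's inequality \cite{Si}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So $W$ has Gaussian measure at least $(1-q^{-2})^N\ge e^{-2D/q}$. Ball's functional Santal\'o inequality (see \cite{AKM}) states $\int e^{-\phi}\int e^{-\phi^*}\le(2\pi)^D$ for even convex $\phi$ with Legendre transform $\phi^*$. Here $\phi^*$ is $|w|^2/2$ on $W$ and infinite elsewhere. Hence $\int e^{-\phi}\le(2\pi)^{D/2}e^{2D/q}$.

Let $\xi\in\R^D$ consist of independent absolute values of standard Gaussians. Let $z=\sqrt{2/\pi}\,j^{-1}\sum_{y\in Y}y$ be the mean of $B\xi$. By Lemma~\ref{lem-random}, $\E|B\xi-z|^2\le D$. Let $\gamma$ have density proportional to $e^{-\phi(x-z)}$, and put
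\[f(B)=\E_\xi\,\phi(B\xi-z)-D/2+2D/q.\]
The first claim follows from
\[\int_{\cone B}e^{-\phi(x-z)}dx=|\det B|\,(\pi/2)^{D/2}\,\E_\xi\, e^{|\xi|^2/2-\phi(B\xi-z)}\]
and Jensen's inequality.

We have $\E f\le2D/q$, and exchanging one element of $B$ changes $f$ by at most $2L$. For a determinantal measure on $D$-sets and such a function, Pemantle and Peres \cite{PP} proved $\Pr(|f-\E f|\ge r)\le2e^{-r^2/(8L^2D)}$. This subgaussian tail gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}\,ii)]
Make each subfamily $Y$ of $jD$ vectors isotropic in its own coordinates, keeping the given ones for $Y=a$. Write $[B]_Y$ for $|\det B|$ computed there, and $f_Y$ for the function of Lemma~\ref{lem-step}. For an ordered partition $\mathbf B=(B_1,\dots,B_k)$ of $a$ into $D$-sets, put $Y_j=B_1\cup\dots\cup B_j$. We claim
\begin{equation}\label{eq-compare}
\prod_j|\det B_j|\le\prod_j[B_j]_{Y_j}.
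\end{equation}
Let $Y$ be isotropic of size $jD$, and let $U$ be invertible. By concavity of the logarithm,
\[\sum_{y\in Y}\log|Uy|^2\ge\sum_{y\in Y}y^T\log(U^TU)\,y=j\log\det U^TU.\]
So replacing each $y$ by $Uy/|Uy|$ does not increase the product of the absolute determinants over a partition of $Y$. Hence $\prod_{l\le j}[B_l]_{Y_{j+1}}\le\prod_{l\le j}[B_l]_{Y_j}$, and \eqref{eq-compare} follows by induction.

Let $Z=\sum_{\mathbf B}\prod_j(\det B_j)^2$. This is the coefficient of $\lambda_1\cdots\lambda_N$ in $\det(\sum\lambda_ia_ia_i^T)^k$. For positive semidefinite $N\times N$ matrices $Q_1,\dots,Q_N$ with trace $1$ and sum $I$, Gurvits \cite{Gu} proved that this coefficient of $\det\sum\lambda_iQ_i$ is at least $N!/N^N$. With $Q_i=a_ia_i^T\otimes I_k/k$ we get
\[Z\ge(k/e)^N\ge(k!)^D(e\sqrt k)^{-D}.\]

Consider two probability distributions on ordered partitions:
\[\nu(\mathbf B)=Z^{-1}\prod_j(\det B_j)^2,\qquad\sigma(\mathbf B)=\prod_j[B_j]_{Y_j}^2/j^D.\]
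Under $\sigma$ the blocks $B_k,B_{k-1},\dots$ are drawn in turn as in Lemma~\ref{lem-step}. By \eqref{eq-compare}, $\nu\le(e\sqrt k)^D\sigma$. Put $F=\sum_jf_{Y_j}(B_j)$ and $s=q^{-1/2}$. Then
\[s\,\E_\nu F\le\log\E_\nu e^{sF}\le D\log(e\sqrt k)+2sN/q+C_0s^2N\log q,\]
so $\E_\nu F\le O(N\log q/\sqrt q)$. Now iterate Lemma~\ref{lem-recursion} with the measures of Lemma~\ref{lem-step}, and use \eqref{eq-compare}:
\[M(a)\ge2^{-N}\sum_{\mathbf B}e^{-F}\prod_j|\det B_j|\,[B_j]_{Y_j}\ge2^{-N}Z\,e^{-\E_\nu F}.\]
Lemma~\ref{lem-count} completes the proof.
\end{proof}

\begin{remark*}
If $k$ is even and $a$ consists of $k/2$ copies of each vector $\pm e_l$, then $M(a)=((k/2)!)^{2D}$, which is roughly $2^{-N}(k!)^D$. So one should not expect a constant below $2$ from $M$ alone.
\end{remark*}

\section{On the number of Birch partitions in the plane}\label{sec-plane}
Let $X\subset\R^2$ be generic with $n=3k+1$ points. The \emph{depth} of $p$ in a set $R$ is the least number of points of $R$ in a closed halfplane containing $p$. We choose most blocks as a Birch partition for a suitable point $p$. The first lemma completes them, by a variant of Birch's construction \cite{Bi}.

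\begin{lemma}\label{lem-complete}
For each $p\in\conv X$ there is a set $Z\subset X$, $|Z|\le4$, with the following property. Let $\mathcal F$ consist of $k-m$ disjoint triples from $X\setminus Z$ whose hulls contain $p$. Suppose that $p$ has depth at least $m+b$ in the set $R$ of the remaining $3m+1$ points, where $b\ge1$ is an integer. Then $\mathcal F$ extends to at least $k^{-2}(b/e^2)^{2m}$ Tverberg partitions.
\end{lemma}
\begin{proof}
Let $p'$ be an extreme point of the intersection of all hulls of subsets of $X$ that contain $p$. It is a point of $X$ or the crossing of two segments. Let $Z$ be this point or the four endpoints; it provides one or two blocks. Every hull containing $p$ contains $p'$, so $p'$ also has depth at least $m+b$ in $R$.

Write $|R\setminus Z|=3m'$, where $m'\in\{m,m-1\}$. A halfplane bounded by a generic line through $p'$ contains at least $m'+b-1$ points of $R\setminus Z$. In particular $m'+b-1\le3m'/2$.

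Number these $3m'$ points cyclically around $p'$, and cut $[m']$ into $\lceil m'/b\rceil$ intervals $I$ of length at most $b$. If $i,i',i''$ lie in one interval, then each gap of the triple $\{i,m'+i',2m'+i''\}$ contains at most $m'+b-2$ points. So no halfplane through $p'$ misses the triple, and its hull contains $p'$. As $|I|!\ge b^{|I|}e^{-b}$, we obtain $\prod_I(|I|!)^2\ge(b/e^2)^{2m'}$ Birch partitions of $R\setminus Z$ for $p'$.
\end{proof}

Next we need the theorem of Boros and F\"uredi \cite{BF} for weights that depend on the chosen point.

\begin{lemma}\label{lem-BF}
Let $Y$ be a finite list of points in $\R^2$. Let $\lambda_p$ be a positive probability measure on $Y$ that depends continuously on $p\in\R^2$. Then there are $p$ and $t\ge1/3$ such that, for $\lambda_p$:
\begin{enumerate}[\rm a)]
\item Every closed halfplane containing $p$ has mass at least $t$. Three closed halfplanes with $p$ on their boundaries cover the plane and have interiors of mass at most $t$.
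\item The hull of three independent points contains $p$ with probability at least $2/9$.
\end{enumerate}
\end{lemma}
\begin{proof}
Spread each atom uniformly over a disc of radius $\varepsilon$. It suffices to treat these measures, since a) and b) pass to a subsequential limit as $\varepsilon\to0$.

Let $U(p)$ be the set of inner unit normals of the halfplanes through $p$ of least mass. The map $p\mapsto\conv U(p)$ is upper semicontinuous, and it points outward on a large circle centered at a point of $Y$. By Kakutani's theorem, $0\in\conv U(p)$ for some $p$. So three halfplanes of the least mass $t$ cover the plane, which gives a).

Let $\alpha$ be the distribution of directions from $p$, and let $\bar\alpha$ be the sum of $\alpha$ and its antipodal image. Put $g(\theta)=\alpha([\theta,\theta+\pi])-\frac12$ and $h=\frac12-t$. Then $|g|\le h$, $g(\theta+\pi)=-g(\theta)$ and $|dg|\le d\bar\alpha$.

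A triangle misses $p$ exactly when its directions lie in a half circle. Singling out the first or the last direction shows that this has probability $3\int(\frac12+g)^2d\alpha=3\int(\frac12-g)^2d\alpha$. Averaging, the probability in b) is $\frac14-\frac32\int g^2d\bar\alpha$.

If $h>0$, the three minimal halfplanes and their complements alternate around the circle. So $g$ runs between $-h$ and $h$ six times, and
\[\int(h^2-g^2)\,d\bar\alpha\ge6\int_{-h}^h(h^2-s^2)\,ds=8h^3.\]
Hence $\int g^2d\bar\alpha\le2h^2-8h^3\le\frac1{54}$, which also holds for $h=0$. This gives b).
\end{proof}

The lemma yields a fractional Birch partition of large entropy. We write $\KL$ for relative entropy.

\begin{lemma}\label{lem-fractional}
Let $\mu$ be a positive probability measure on a finite list $Y$ of points in $\R^2$. There are a point $p$ and a symmetric probability measure $\nu$ on $Y^3$ with marginals $\mu$, supported on triples whose hull contains $p$, such that $\KL(\nu\|\mu^3)\le\log\frac92$.
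\end{lemma}
\begin{proof}
Let $\mathcal T_p$ be the set of triples whose hull contains $p$. For $f:Y\to\R$ with $\int f\,d\mu=0$ put
\[\psi_p(f)=\int_{\mathcal T_p}e^{f(x)+f(y)+f(z)}\,d\mu^3.\]
Suppose that every $p$ has an $f$ with $\psi_p(f)<2/9$. The same $f$ works near $p$, and $\psi_p$ is convex. So a partition of unity gives such functions $f_p$ depending continuously on $p$. Since $\int e^{f_p}d\mu\ge1$, the normalized measures $e^{f_p}\mu$ contradict Lemma~\ref{lem-BF}\,b).

Hence $\psi_p\ge2/9$ for some $p$. By the Gibbs variational principle, $\log\psi_p(f)$ is the maximum of $3\int f\,d\nu_1-\KL(\nu\|\mu^3)$ over symmetric $\nu$ on $\mathcal T_p$, where $\nu_1$ is the marginal. By the minimax theorem, one $\nu$ makes this expression at least $\log\frac29$ for all $f$. This forces $\nu_1=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-plane}]
Fix a small $\delta>0$ and let $k$ be large. We show
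\begin{equation}\label{eq-goal}
\log T(X)\ge2k\log k-2k-O(\delta\log(1/\delta))\,k
\end{equation}
with an absolute implied constant. By Stirling's formula this suffices. Apply Lemma~\ref{lem-BF} to the uniform measure on $X$, obtaining $p_0$ and $t$. Write $\lceil tn\rceil=k+b$. Then $b\ge1$, and $p_0$ has depth at least $k+b$.

\medskip\noindent\emph{Case 1: $b\le\delta k$.}
Each of the three covering halfplanes contains at most $k+b+2$ points. Let $G_j$ be the set of points of $X$ that lie only in the $j$-th one. Then $|G_j|\ge k-2b-3>0$, so the three normals span the plane positively. Given a halfplane through $p_0$, its outer normal is a nonnegative combination of two of the three inner normals. So it contains some $G_j$ entirely. In particular, every triangle with one vertex in each $G_j$ contains $p_0$.

Order each $G_j$ by angle around $p_0$, and put $m=8b+13$. Take $Z$ from Lemma~\ref{lem-complete} for $p_0$. Choose $G_j'\subset G_j\setminus Z$ of size $k-m$, avoiding the first and the last $3b+3$ points of $G_j$. Let $R=X\setminus\bigcup G_j'$.

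Consider a halfplane through $p_0$, containing $G_1$ say. If it misses $G_2'\cup G_3'$, it contains at least $(k+b)-(k-m)=m+b$ points of $R$. Otherwise it contains one end of $G_2$ or $G_3$, and hence at least $(k-2b-3)-(k-m)+(3b+3)=m+b$ points of $R$. Lemma~\ref{lem-complete} gives
\[T(X)\ge((k-m)!)^2k^{-2}(b/e^2)^{2m}\ge(k!)^2k^{-2}\big(b/(e^2k)\big)^{42b},\]
and \eqref{eq-goal} follows.

\medskip\noindent\emph{Case 2: $b>\delta k$.}
Put $\kappa=\delta^2/4$. Let $\mu$ give mass $(1-\kappa)/n$ to each point of $X$, and mass $\kappa$ to an extra point at $p_0$. The extra point will provide spare depth. Take $p$ and $\nu$ from Lemma~\ref{lem-fractional}, and $Z$ from Lemma~\ref{lem-complete} for $p$.

Fix $L\ge16/\kappa$ with $\kappa\log(L/6)\ge\log9$. Draw $L$ lines through $p$, avoiding $X\setminus\{p\}$, so that each double wedge contains at most $2n/L$ points. A \emph{class} $V$ is the part of $X\setminus Z$ in one wedge. Take three classes from different double wedges. Either all triangles with one vertex in each contain $p$, or none does. In the first case we call the three classes a \emph{pattern} $\tau$. Let $\nu_\tau$ and $w_\tau=6\prod_{V\in\tau}\mu(V)$ be the masses of its triples under $\nu$ and $\mu^3$.

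A triple in the support of $\nu$ that has no pattern uses the extra point, or a point of $Z$, or two points from one double wedge. The first two events have mass at most $3\kappa+12/n$. The third has $\mu^3$-measure at most $6/L$, and hence mass at most $\kappa$, by the inequality $\nu(A)\log(1/\mu^3(A))\le\KL(\nu\|\mu^3)+\log2$. So $\sum\nu_\tau\ge1-5\kappa$. Coarsening does not increase relative entropy, which gives
\begin{equation}\label{eq-entropy}
\sum_\tau\nu_\tau\log(\nu_\tau/w_\tau)\le\log\tfrac92+O(\delta).
\end{equation}

We use $n_\tau=\lfloor(1-\delta)k\nu_\tau\rfloor$ triangles of each pattern $\tau$. Write $j=\sum n_\tau=k-m$, so that $m\le2\delta k$. The triangles need $u_V=\sum_{\tau\ni V}n_\tau\le3k\mu(V)\le|V|$ points from the class $V$. Fix such points in each class, and let $R$ be the rest of $X$. The fixed points can be split into these triangles in
\[Q=\prod_Vu_V!\Big/\prod_\tau n_\tau!\]
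ways. The log-sum inequality gives $\sum u_V\log u_V\ge\sum u_V\log(3j\mu(V))$. With Stirling's formula and \eqref{eq-entropy},
\[\log Q\ge\sum_\tau n_\tau\log\frac{9j^3w_\tau}{2n_\tau}-2j-o(k)\ge2j\log k-2k-O(\delta)k.\]
Rounding down affects only $O(L^3)$ terms, each by $O(\log k)$.

It remains to bound the depth of $p$ in $R$. Let $H$ be a closed halfplane bounded by one of the $L$ lines, and let $h=|H\cap X|$. Every triple in the support of $\nu$ meets $H$. So $\mu(H)\ge1/3$, and at most $(1-\delta)k(3\mu(H)-1)$ of our triangles have two vertices in $H$. Therefore
\[|H\cap R|-m\ge h-k-(1-\delta)\big(3k\mu(H)-k\big).\]
If $p_0\notin H$, then $k\le3k\mu(H)\le(1-\kappa)h$, and the right side is at least $\kappa h\ge\kappa k$. If $p_0\in H$, then $h\ge(1+\delta)k$ and $3k\mu(H)\le h+3\kappa k$, and the right side is at least $\delta^2k-3\kappa k=\kappa k$.

Any other halfplane through $p$ differs from such an $H$ only within one double wedge. So $p$ has depth at least $m+\kappa k/2$ in $R$. Lemma~\ref{lem-complete} gives $T(X)\ge Q\,k^{-2}(\kappa k/(2e^2))^{2m}$, and \eqref{eq-goal} follows.
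\end{proof}

\section{Further directions}\label{sec-further}
Let $c_d$ be the largest number with this property: for every finite $Y\subset\R^d$, some point lies in the hull of $d+1$ independent uniform points of $Y$ with probability at least $c_d$. This is the constant of the first selection lemma. Bukh, Matou\v{s}ek and Nivasch \cite{BMN} proved $c_d\le D!/D^D$. Equality holds for $d\le2$ and is, as far as we know, open for all $d\ge3$.

\begin{proposition}\label{prop-selection}
Fix $d$ and $K\ge1$. If $T(X)\ge(K+o(1))^{-N}(k!)^d$ for all $X$ as $q\to\infty$, then $c_d\ge K^{-D}D!/D^D$.
\end{proposition}
\begin{proof}
Let $|Y|=n$, and let $F$ be the largest number of $D$-tuples from $Y$ whose hulls share a point. Replace each point of $Y$ by a generic cloud of $Dt$ points, with one more point in one cloud. Then $k=nt$. Make the clouds so small that the hulls of some blocks can meet only if the hulls of their images in $Y$ do.

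By genericity, a Tverberg partition has at least $k'=k-d$ blocks of size $D$. Order $k'$ such blocks, and order the points in each. Their images form one of $O(F^{k'})$ sequences of tuples, with a constant depending only on $Y$. Each sequence lifts in at most $((Dt+1)!)^n$ ways, and boundedly many points remain. Hence
\[T(X)\,k'!\,(D!)^{k'}\le O(F^{k'})\,((Dt+1)!)^n.\]
Taking $k$-th roots and letting $t\to\infty$ gives $F\ge K^{-D}D!\,(n/D)^D$.
\end{proof}

So Sierksma's conjecture implies $c_d=D!/D^D$. Unconditionally, Theorem~\ref{thm-main}\,ii) gives
\[c_d\ge2^{-(d+1)}\frac{(d+1)!}{(d+1)^{d+1}}\ge(2e)^{-(d+1)}.\]
For large $d$ this improves Gromov's bound $2d/((d+1)!\,(d+1))$ from \cite{Gr}. Two problems suggest themselves.

\begin{problem}
Lower the constant $2$ in Theorem~\ref{thm-main}\,ii). For $d=3$, does Lemma~\ref{lem-BF}\,b) hold for tetrahedra with the constant $3/32$?
\end{problem}

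\begin{problem}
Remove the factor $(1-\varepsilon)^q$ from Theorem~\ref{thm-plane}. Our proof uses a single Tverberg point, whereas some extremal sets spread their partitions over many points.
\end{problem}

\end{document}
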